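\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathcal{F}}
\renewcommand{\Re}{\operatorname{Re}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\title[The threshold for blowup]{The threshold for blowup for the cubic wave equation in high space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study radial solutions of the focusing cubic wave equation in all sufficiently large space dimensions. We prove that the explicit self-similar solution of Glogi\'c and Sch\"orkhuber lies on a Lipschitz hypersurface of initial data which separates blowup from global existence. Solutions on the hypersurface blow up with this profile, those on one side approach the ODE blowup, and those on the other side exist for all positive times and decay. Near the threshold the global solutions have a universal shape, and their maximal amplitude obeys a power law. This establishes, in high dimensions, the critical behavior observed numerically for energy supercritical wave equations.
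\end{abstract}
\maketitle

\section{Introduction}

This paper is about real radial solutions of the focusing cubic wave equation
\begin{equation}\label{NLW}
\partial_t^2u-\Delta u=u^3,\qquad u[0]=(u_0,u_1),
\end{equation}
where $x\in\R^d$, $d\ge5$, and $u[t]:=(u(t,\cdot),\partial_tu(t,\cdot))$. If $u$ is a solution, then so is $\mu u(\mu t,\mu x)$ for $\mu>0$. This scaling preserves the norm of $\dot H^{\frac d2-1}\times\dot H^{\frac d2-2}$, whereas the conserved energy involves only one derivative. The problem is therefore \textit{energy supercritical}.

\subsection{Explicit blowup solutions and the threshold conjecture}

Small solutions of Eq.~\eqref{NLW} disperse. Large ones may break down, as the ODE blowup solution
\[ u_T(t,x)=\frac{\sqrt2}{T-t} \]
shows. Donninger and Sch\"orkhuber \cite{DS} proved that $u_T$ is stable under radial perturbations for odd $d\ge5$, and Ostermann \cite{Ost} removed the restrictions on symmetry and dimension. Since both kinds of behavior are stable, one would like to know what separates them.

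Bizo\'n, Chmaj and Tabor \cite{BCT} studied this question numerically for a supercritical power in three dimensions. They found that generic blowup is of ODE type and that data tuned to the borderline of blowup approach a second self-similar solution, which has a single unstable mode. This parallels Choptuik's critical phenomena in gravitational collapse \cite{Cho}. For Eq.~\eqref{NLW} the candidate for the critical solution is explicit. It was discovered by Glogi\'c and Sch\"orkhuber \cite{GS} and reads
\[ u_T^*(t,x)=\frac{\kappa\,(T-t)}{(T-t)^2+b|x|^2},\qquad b:=\frac3{d-4},\quad\kappa:=\sqrt{8(1+b)}. \]
The \textit{threshold conjecture}, supported by the simulations of Glogi\'c, Maliborski and Sch\"orkhuber \cite{GMS}, asserts that the stable manifold of $u_T^*$ has codimension one and separates ODE blowup from dispersion.

Perturbation theory around $u_T^*$ can produce the manifold, and for $d=7$ this was done in \cite{GS}. It gives no information on a solution that has left the vicinity of $u^*_T$. That is a large data problem, for which the energy is of no help. We solve it when $d$ is large.

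\subsection{Solutions in lightcones}

Let $\Gamma_T:=\{(t,x):0\le t<T,\ |x|\le T-t\}$.

\begin{definition}
A \textit{solution} on $\Gamma_T$, or on $[0,T)\times\R^d$, is a continuous function on that set which satisfies Eq.~\eqref{NLW}, including the initial conditions, in the sense of distributions.
\end{definition}

The difference of two solutions satisfies a linear wave equation with a locally bounded potential. Hence, solutions are unique in backward lightcones. By Moser's inequality they retain the local Sobolev regularity of their data.

\subsection{The main result}

Fix any $k>\frac d2$ and let $\mathcal H$ be the space of real radial pairs in $H^k\times H^{k-1}(\R^d)$.

\begin{theorem}\label{Main}
There are $d_0$ and $\gamma>0$ such that for every $d\ge d_0$ there exist a radial Schwartz pair $h$ and constants $\delta,M>0$ with the following property. For every $v\in\mathcal H$ with $\|v\|_{\mathcal H}\le\frac\delta M$ there is a number $\alpha_*=\alpha_*(v)\in(-\delta,\delta)$ such that the solution of Eq.~\eqref{NLW} with data
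\begin{equation}\label{Data}
u[0]=u_1^*[0]+v+\alpha h,\qquad|\alpha|\le\delta,
\end{equation}
behaves as follows.
\begin{enumerate}[i)]
\item If $\alpha=\alpha_*$, then $u$ exists on $[0,T_*)\times\R^d$ for some $T_*=T_*(v)$ close to $1$, and
\[ (T_*-t)\|u(t,\cdot)-u^*_{T_*}(t,\cdot)\|_{L^\infty(\R^d)}\lesssim(T_*-t)^\gamma. \]
\item If $\alpha>\alpha_*$, then $u$ exists on $\Gamma_T$ for some $T$ close to $1$, and
\[ (T-t)\|u(t,\cdot)-u_T(t,\cdot)\|_{L^\infty(|x|\le T-t)}\lesssim(T-t)^{\frac12}. \]
\item If $\alpha<\alpha_*$, then $u$ exists and is bounded on $[0,\infty)\times\R^d$, and
\[ \lim_{t\to\infty}\|u(t,\cdot)\|_{L^\infty(\R^d)}=0. \]
\end{enumerate}
The map $v\mapsto\alpha_*(v)$ is Lipschitz continuous and $\alpha_*(0)=0$.
\end{theorem}

\begin{remark}
We do not compute $d_0$. The conjecture remains open for $d=5$ and $d=7$, where the simulations in \cite{GMS} were carried out, and also for nonradial data. In case ii) we describe the blowup at the origin, as in \cite{DS}, and make no assertion outside $\Gamma_T$.
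\end{remark}

\begin{remark}
The data \eqref{Data} inherit the slow decay of $u_1^*$ and have infinite energy. By finite speed of propagation they can be truncated without changing the solution in any prescribed bounded region of spacetime. We do not study the truncated solutions at later times.
\end{remark}

The proof also yields the two other features of critical collapse, namely power law scaling and universality.

\begin{theorem}[Critical behavior]\label{Main2}
For $d\ge d_0$ there are a number $\lambda_d$, with $\lambda_d\to2$ as $d\to\infty$, and a nonzero bounded radial solution $u_\sharp$ on $\R^{1+d}$, both depending only on $d$, such that the following holds. In case iii) of Theorem \ref{Main} there is a scale $\mu\simeq(\alpha_*-\alpha)^{1/\lambda_d}$ with
\[ \|u\|_{L^\infty([0,\infty)\times\R^d)}\simeq\mu^{-1}, \]
and for every $v$,
\[ \mu\,u(T_*+\mu t,\mu x)\to u_\sharp(t,x)\quad\text{in }L^2_{\mathrm{loc}}(\R^{1+d})\text{ as }\alpha\uparrow\alpha_*. \]
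\end{theorem}

\subsection{Related results}

Besides \cite{DS,Ost}, we mention the work of K\'ad\'ar and Li \cite{KL} on the stability of ODE blowup along a whole blowup surface. Other supercritical blowup solutions were constructed by Dai and Duyckaerts \cite{DD} and by Collot \cite{Col}.

The closest predecessor of this paper is \cite{GS}, where the analogue of statement i) is proved in a backward lightcone for $d=7$, without symmetry. Corresponding results for the quadratic equation are contained in \cite{CGS,CDGMS}. The stability of global self-similar solutions of the cubic equation is the subject of recent work by Sanwal, Sch\"orkhuber and Wallauch \cite{SSW}. To our knowledge, statements ii) and iii) and Theorem \ref{Main2} were not known for Eq.~\eqref{NLW} in any supercritical dimension.

In the energy critical case a threshold is formed by the center-stable manifold of the static ground state, see Krieger, Nakanishi and Schlag \cite{KNS}. There, the fate of the departing solutions is decided by variational and virial arguments. For the conformal cubic equation in three dimensions, Duyckaerts and Negro \cite{DN} determined the threshold within a two-parameter family that reduces to an ODE.

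Treating $1/d$ as a small parameter is a familiar device in the physics literature on general relativity \cite{EH}. The product of radial Fourier transforms which makes it rigorous here is Kingman's convolution \cite{Kin}.

\subsection{Strategy of the proof}

In the variable $y=|x|^2/(2d)$ the radial Laplacian is $\partial_y+\frac{2y}d\partial_y^2$. As $d\to\infty$, Eq.~\eqref{NLW} formally turns into
\begin{equation}\label{Limit}
\partial_t^2u=\partial_yu+u^3.
\end{equation}
This equation has an additional symmetry, translation in $y$. Applied to the limit of $u^*_0$ it produces the solutions $-2\sqrt2\,t/(t^2+6y+c)$, which are known from the study of nonlinear heat equations \cite{CM}. For $c<0$ they end in ODE blowup and for $c>0$ they are global. Thus, both branches of the unstable manifold are explicit in the limit. For finite $d$ we set
\begin{equation}\label{Uc}
U_c(t,x):=-\frac{\kappa t}{q},\qquad q:=t^2+c+b|x|^2,
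\end{equation}
so that $U_0=u_0^*$. Since $2bd-6=8b$, a direct calculation gives
\begin{equation}\label{Residual}
(\partial_t^2-\Delta)U_c-U_c^3=-8\kappa bc\,t\,q^{-3},
\end{equation}
which is of order $1/d$.

The difficulty is that Eq.~\eqref{Limit} is a heat equation solved sideways, and that the usual Sobolev theory requires $d/2$ derivatives and comes with constants depending on $d$. We proceed as follows.
\begin{itemize}
\item We write the equation in weighted $L^1$ spaces of the radial frequency. The free flow is then independent of $d$, and the product is bounded uniformly in $d$ by the mean value inequality. The case $d=\infty$ becomes a regular limit.
\item For $d=\infty$ we solve the spectral problem at $U_0$ by means of a three-term recurrence. The linearized flows converge in norm, so the result persists for large $d$.
\item We construct the threshold solutions by correcting the unstable modes and varying the blowup time, as in \cite{DS,GS}. All other nearby solutions follow a rescaled copy of $U_{-1}$ or $U_1$ up to an error $O(1/d)$.
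\item For $U_{-1}$ we prove that the basin of attraction of the ODE blowup has a size independent of $d$.
\item For $U_1$ we need dispersion. We prove a spacetime estimate which loses only the factor $d^{1/4}$, and this loss is absorbed by the smallness of the error.
\end{itemize}

\section{Notation}

The dimension $d$ is always assumed to be large. \textit{The constants implicit in $\lesssim$, $\simeq$ and $O(\cdot)$ do not depend on $d$.} The letter $\omega$ denotes the variable in $(0,\infty)$ and $\Omega$ ranges over $2^{\mathbb Z}$. For $f:(0,\infty)\to\C$ we put $f_\Omega:=1_{[\Omega,2\Omega)}f$ and
\begin{gather*}
|f|_\sigma:=\int_0^\infty\omega^\sigma|f|\,d\omega,\qquad\|f\|:=|f|_{-\frac12},\qquad\|f\|_H^2:=\int_0^\infty|f|^2\frac{d\omega}\omega,\\
\|f\|_Y:=\sum_\Omega\|f_\Omega\|_H,\qquad\|f\|_Z:=\|f\|_Y+\|\omega f\|_Y.
\end{gather*}
The real Banach spaces with norms $\|\cdot\|$, $\|\cdot\|_Y$, $\|\cdot\|_Z$ are called $X$, $Y$, $Z$. By Cauchy--Schwarz, $|f|_\sigma\lesssim\|\omega^{\sigma+1}f\|_Y$. In particular, $|f|_\sigma\lesssim\|f\|_Z$ for $\sigma\in[-1,0]$. The dilation $D_\mu f(\omega):=f(\omega/\mu)$ satisfies $|D_\mu f|_\sigma=\mu^{1+\sigma}|f|_\sigma$ and $\|D_\mu f\|_Y\simeq\|f\|_Y$.

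\section{The radial wave equation in frequency variables}

\subsection{Product estimates}

For an integrable function or a finite measure $f$ on $[0,\infty)$ we define
\[ \F f(x):=\int_0^\infty j(\omega x)f(\omega)\,d\omega,\qquad j(x):=\int_{\mathbb S^{d-1}}\cos(x\cdot\theta)\,d\theta, \]
where $d\theta$ has total mass one. Then $\|\F f\|_{L^\infty}\le|f|_0$, and the Fourier transform of $\F f$ is a constant multiple of $|\xi|^{1-d}f(|\xi|)$. We have $\F f\cdot\F g=\F(f\star g)$, where $f\star g$ is defined by
\begin{equation}\label{Star}
\int w\,(f\star g)=\iiint w\Big(\sqrt{\omega_1^2+\omega_2^2+2s\omega_1\omega_2}\Big)p_d(s)f(\omega_1)g(\omega_2)\,ds\,d\omega_1d\omega_2
\end{equation}
for test functions $w$. Here, $p_d$ is the probability density on $[-1,1]$ proportional to $(1-s^2)^{\frac{d-3}2}$. Since $p_d\le\sqrt d$, a change of variables gives
\begin{equation}\label{Kernel}
(f\star g)(\omega)=\iint K(\omega,\omega_1,\omega_2)f(\omega_1)g(\omega_2)\,d\omega_1d\omega_2,\qquad0\le K\le\frac{\sqrt d\,\omega}{\omega_1\omega_2}.
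\end{equation}
We also admit $d=\infty$. In this case $p_\infty:=\delta_0$ and $\F f(y):=\int e^{-\omega^2y}f(\omega)\,d\omega$.

\begin{lemma}\label{Newton}
Let $w>0$ be nonincreasing and, if $d<\infty$, let $w(|\cdot|)$ be superharmonic on $\R^d$. Then
\[ \int w\,|f\star g|\le\iint w(\max\{\omega_1,\omega_2\})|f(\omega_1)||g(\omega_2)|\,d\omega_1d\omega_2. \]
In particular, $|f\star g|_{\sigma_1+\sigma_2}\le|f|_{\sigma_1}|g|_{\sigma_2}$ if $\sigma_1,\sigma_2\le0$ and $\sigma_1+\sigma_2\ge-4$.
\end{lemma}

\begin{proof}
For $d<\infty$, the $s$-integral in Eq.~\eqref{Star} is the mean of $w(|\cdot|)$ over a sphere of radius $\omega_2$ whose center has modulus $\omega_1$. It is at most $w(\omega_1)$ and, by symmetry, at most $w(\omega_2)$. The case $d=\infty$ is obvious.
\end{proof}

The next two lemmas concern $d<\infty$. We will use that, by summing a geometric series,
\begin{equation}\label{Geo}
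\|\omega^\sigma F\|_Y\lesssim\Omega^{\sigma+2}\|\omega^{-2}F\|_H\quad\text{if }\operatorname{supp}F\subset[0,6\Omega]\text{ and }\sigma\in[-1,0].
\end{equation}

\begin{lemma}\label{ProdY}
If $\sigma_1,\sigma_2\le0$ and $\sigma:=\sigma_1+\sigma_2\ge-1$, then
\[ \|\omega^\sigma(f\star g)\|_Y\lesssim\|\omega^{\sigma_1}f\|_Y\,|g|_{\sigma_2}. \]
\end{lemma}

\begin{proof}
The function $\omega$ corresponds to the superharmonic density $|\xi|^{2-d}$ on $\R^d$. Therefore $\omega\star|g|\le|g|_0\,\omega$, and Cauchy--Schwarz yields
\[ \omega^{-1}|f\star g|^2\le|g|_0\,\big((\omega^{-1}|f|^2)\star|g|\big). \]
We may assume $f=f_{\Omega_1}$ and $g=g_{\Omega_2}$. With $\Omega:=\max\{\Omega_1,\Omega_2\}$, Lemma \ref{Newton} for $w=\omega^{-4}$ gives $\|\omega^{-2}(f\star g)\|_H\le\Omega^{-2}\|f\|_H|g|_0$. Now apply Eq.~\eqref{Geo}.
\end{proof}

Let $\langle g\rangle_\Omega$ be the smallest constant such that
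\[ \|\omega^{-2}(F\star g)\|_H\le\langle g\rangle_\Omega\|\omega^{-2}F\|_H\quad\text{whenever }\operatorname{supp}F\subset[0,4\Omega]. \]
The following bound is our substitute for Strichartz estimates.

\begin{lemma}\label{Disp}
If $g$ has compact support in $(0,\infty)$, then
\[ \int_\R\langle e^{-it\omega}g\rangle_\Omega^2\,dt\lesssim\sqrt d\,\Omega\,\|g\|_H^2. \]
\end{lemma}

\begin{proof}
We bound the operator norm by the Hilbert--Schmidt norm and use Plancherel's theorem in $t$. By Eq.~\eqref{Kernel}, the integral is at most
\begin{multline*}
2\pi\iiint_{\omega_1\le4\Omega}K^2\Big(\frac{\omega_1}\omega\Big)^5|g(\omega_2)|^2\,d\omega\,d\omega_1d\omega_2\\
\le2\pi\sqrt d\iint_{\omega_1\le4\Omega}\Big(\int K\Big(\frac{\omega_1}\omega\Big)^4d\omega\Big)\frac{|g(\omega_2)|^2}{\omega_2}\,d\omega_1d\omega_2.
\end{multline*}
The inner integral is at most $1$ by Lemma \ref{Newton}.
\end{proof}

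\subsection{The evolution equation}

We write $u(t,\cdot)=\F f(t)$ and $a:=f+i\omega^{-1}\partial_tf$. Then Eq.~\eqref{NLW}, or Eq.~\eqref{Limit} if $d=\infty$, becomes
\begin{equation}\label{Evol}
(\partial_t+i\omega)a=N(a):=i\omega^{-1}(\Re a\star\Re a\star\Re a),
\end{equation}
which we understand in the Duhamel sense. The scaling symmetry is $a(t)\mapsto D_\mu a(\mu t)$. By Lemma \ref{Newton},
\begin{equation}\label{Tri}
\|\omega^{-1}(f_1\star f_2\star f_3)\|\le\|f_1\|\|f_2\|\|f_3\|.
\end{equation}
Hence, Eq.~\eqref{Evol} is locally well-posed in $X$, in both time directions and uniformly in $d\le\infty$. For $d<\infty$, a solution which is also continuous with respect to $|\cdot|_0$ yields the solution $u=\F\Re a$ of Eq.~\eqref{NLW}. By Plancherel's theorem, $\|\omega^\sigma a\|_H$ is a constant multiple of the norm of $u[t]$ in $\dot H^{\frac d2-1+\sigma}\times\dot H^{\frac d2-2+\sigma}$. Thus, $\mathcal H$ embeds into $Z$, with a constant depending on $d$, and we identify data with their images.

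\subsection{The approximate solutions}

Let $G$ be a standard Gaussian vector in $\R^d$ and $\zeta:=2b|G|^2$. Then $\zeta\to6$ in probability and $\mathbb E\zeta^r\to6^r$ for every $r\in\R$ as $d\to\infty$. For $d=\infty$ we put $\zeta:=6$ and $\kappa:=2\sqrt2$. Let $\ell:=\sqrt{t^2+c}>0$. From
\[ q^{-m}=\frac1{(m-1)!}\int_0^\infty s^{m-1}e^{-s\ell^2}\,\mathbb E\,e^{i\sqrt{2bs}\,x\cdot G}\,ds \]
we obtain $q^{-m}=\F k_m$ with
\[ k_m(\omega):=\frac2{(m-1)!}\,\mathbb E\big[\zeta^{-m}\omega^{2m-1}e^{-\ell^2\omega^2/\zeta}\big]. \]
For $d=\infty$ this holds with $q=\ell^2+6y$. For fixed $m\ge1$ and $\sigma>-2m$, scaling and Minkowski's inequality give
\begin{equation}\label{km}
|k_m|_\sigma\lesssim\|\omega^{\sigma+1}k_m\|_Y\lesssim\ell^{-2m-\sigma}.
\end{equation}
Moreover, $k_m$ converges in $|\cdot|_\sigma$ to its version for $d=\infty$, since the expression under the expectation depends continuously on $\zeta$ and has norm proportional to $\zeta^{\sigma/2}$.

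The function $U_c$ corresponds to
\[ a_c(t)=-\kappa tk_1+i\kappa\omega^{-1}(2t^2k_2-k_1)\in X, \]
and $D_\mu a_c(\mu t)=a_{c/\mu^2}(t)$. Although $a_c(t)\notin Z$, Eq.~\eqref{km} shows that $\Re a_c(t)$ and all derivatives of $a_c(t)$ with respect to $t$ and $c$ belong to $Z$. By Eq.~\eqref{Residual},
\begin{equation}\label{rc}
(\partial_t+i\omega)a_c=N(a_c)+r_c,\qquad\|\omega^{\sigma+1}r_c(t)\|_Y\lesssim\frac{|c||t|}{d\,\ell^{5+\sigma}}\quad(-1\le\sigma\le0).
\end{equation}
If $a$ solves Eq.~\eqref{Evol}, then $z:=a-a_c$ satisfies
\begin{equation}\label{zEq}
(\partial_t+i\omega)z=i\omega^{-1}\big(3f\star f\star\varphi+3f\star\varphi\star\varphi+\varphi\star\varphi\star\varphi\big)-r_c
\end{equation}
with $f:=\Re a_c$ and $\varphi:=\Re z$. Control of $z$ in $X$ implies control in the other norms.

\begin{lemma}\label{Upgrade}
Let $d<\infty$ and let $a\in C([t_0,t_1],X)$ solve Eq.~\eqref{Evol} on an interval where $\ell>0$ and $|t|\lesssim\ell$. Put $\varepsilon(t):=\ell^{\frac12}\|z(t)\|+|c|/(d\ell^2)$. Assume that $z(t_0)\in Z$ and that $\|z(t_0)\|_Y$, $\sup\varepsilon$ and $\int\varepsilon/\ell\,dt$ are $O(1)$. Then $z\in C([t_0,t_1],Z)$ and
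\begin{gather*}
\|z(t)\|_Y\lesssim\|z(t_0)\|_Y+\int_{t_0}^t\frac\varepsilon\ell,\qquad|z(t)|_0\lesssim|z(t_0)|_0+\int_{t_0}^t\frac\varepsilon{\ell^2},\\
\|\omega z(t)\|_Y\lesssim\|\omega z(t_0)\|_Y+\int_{t_0}^t\Big(\frac{|z|_0}\ell+|z|_0^2+\frac\varepsilon{\ell^2}\Big).
\end{gather*}
\end{lemma}

\begin{proof}
By Eq.~\eqref{km}, $\|f\|_Y\lesssim1$, $\|f\|\lesssim\ell^{-\frac12}$ and $|f|_0\lesssim\ell^{-1}$. Lemmas \ref{Newton} and \ref{ProdY} show that Eq.~\eqref{zEq} is locally well-posed in $Z$ and that its right hand side $R$ satisfies
\begin{gather*}
\|R\|_Y\lesssim\frac\varepsilon\ell(1+\|z\|_Y),\qquad|R|_0\lesssim\frac\varepsilon\ell\Big(\frac1\ell+|z|_0\Big),\\
\|\omega R\|_Y\lesssim(1+\|z\|_Y)\Big(\frac1\ell+|z|_0\Big)|z|_0+\frac\varepsilon{\ell^2}.
\end{gather*}
In the first two bounds, one factor is measured in $\|\cdot\|_Y$ or $|\cdot|_0$, namely $f$ if it occurs, and the other two in $X$. Gronwall's inequality gives the first two claims, and the third follows by integration.
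\end{proof}

\section{Proof of Theorem \ref{Main}}

For $t\in[-1,0)$ we introduce similarity coordinates by
\[ \tau:=-\log(-t),\qquad\Phi(\tau):=D_{-t}a(t)-a_0(-1). \]
The free evolution becomes the strongly continuous semigroup
\[ S_0(\tau)g(\omega)=e^{-i\omega(e^\tau-1)}g(e^\tau\omega),\qquad\|S_0(\tau)g\|=e^{-\tau/2}\|g\|. \]
The derivative of $N$ at $a_0(-1)$ is the bounded operator
\[ L'g:=i\omega^{-1}(V\star\Re g),\qquad V:=3\kappa^2k_2|_{\ell=1}. \]
Adding $L'$ to the generator of $S_0$ produces a semigroup $S$ on $X$, and Eq.~\eqref{Evol} is equivalent to
\begin{equation}\label{Duh}
\Phi(\tau)=S(\tau)\Phi(0)+\int_0^\tau S(\tau-\tau')Q(\Phi(\tau'))\,d\tau'.
\end{equation}
Here, $Q$ consists of the quadratic and cubic parts of $N(a_0(-1)+\cdot)$. By Eq.~\eqref{Tri}, on the unit ball of $X$,
\begin{equation}\label{Q}
\begin{split}
\|Q(g)-Q(\tilde g)\|&\lesssim(\|g\|+\|\tilde g\|)\|g-\tilde g\|,\\
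\|Q(g+\tilde g)-Q(g)-Q(\tilde g)\|&\lesssim\|g\|\|\tilde g\|.
\end{split}
\end{equation}

\subsection{The linearized problem}

In this subsection we indicate the dimension by a subscript where necessary.

\begin{lemma}\label{Compact}
The operator $L'_\infty$ is compact on $X$, and $L'_d\to L'_\infty$ in operator norm.
\end{lemma}

\begin{proof}
We write
\[ L_d'g=\int_0^\infty e_d(\omega')\Re g(\omega')\frac{d\omega'}{\sqrt{\omega'}},\qquad e_d(\omega'):=i\sqrt{\omega'}\,\omega^{-1}(V\star\delta_{\omega'})\in X. \]
By Lemma \ref{Newton}, $\|e_d(\omega')\|\lesssim\min\{\sqrt{\omega'},1/\omega'\}$. It thus suffices to show that $e_\infty$ is continuous and that $e_d\to e_\infty$ locally uniformly on $(0,\infty)$.

Since $|V\star\delta_{\omega'}|_{-3}\lesssim\omega'^{-3}$ and $|F|_{-3/2}^2\le|F|_0|F|_{-3}$, we only need these two properties for $V\star\delta_{\omega'}$ in $L^1$. Now $V$ converges in $L^1$ and multiplication by $\delta_{\omega'}$ is a contraction on $L^1$. Hence, we may replace $V$ by a fixed function in $C_c(0,\infty)$. Its push-forward under $\omega\mapsto(\omega^2+\omega'^2+2s\omega\omega')^{1/2}$ depends continuously in $L^1$ on $(s,\omega')$ for $\omega'$ in a compact set and $s$ near $0$. The claim follows from $p_d\to\delta_0$.
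\end{proof}

\subsubsection{Spectral properties for $d=\infty$}

For spectral purposes we complexify $X$, that is, we allow $f$ and $\partial_tf$ to be complex.

\begin{lemma}\label{Modes}
Let $d=\infty$. The only eigenvalues of the generator of $S$ with $\Re\lambda\ge0$ are $1$ and $2$. They are algebraically simple, with eigenvectors $\partial_ta_0(-1)$ and $\partial_ca_c(-1)|_{c=0}$.
\end{lemma}

\begin{proof}
The two eigenvectors arise by differentiating the exact solutions $a_c$. For the converse, let $\Phi$ be a solution of the linearized equation that is bounded in $X$ on $(-\infty,0]$. Then
\[ \Phi(\tau)=\int_{-\infty}^\tau S_0(\tau-\tau')L'\Phi(\tau')\,d\tau'. \]
For $R\ge1$ let $w_R:=\min\{e^{\omega^2/12},R\}$. This weight is nondecreasing, so $\|w_RS_0(\tau)g\|\le e^{-\tau/2}\|w_Rg\|$. Also, $w_R(\sqrt{\omega_1^2+\omega_2^2})\le w_R(\omega_1)e^{\omega_2^2/12}$, and $V$ is a multiple of $\omega^3e^{-\omega^2/6}$. Consequently,
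\[ \|w_RL'g\|\le C\int w_R\min\{1,\omega^{-\frac32}\}|g|\le\tfrac14\|w_Rg\|+C'\|g\| \]
with constants independent of $R$. It follows that $\sup_\tau\|w_R\Phi(\tau)\|\le4C'\sup_\tau\|\Phi(\tau)\|$. Letting $R\to\infty$, we see that the corresponding solution $\psi(t,y)$ of
\[ \partial_t^2\psi=\partial_y\psi+\frac{24t^2}{(t^2+6y)^2}\psi \]
is holomorphic for $\Re y>-t^2/12$.

We apply this to $\Phi(\tau)=e^{\lambda\tau}\Phi_0$, where $\Phi_0$ is an eigenvector and $\Re\lambda\ge0$. Then
\[ \psi=(-t)^{-1-\lambda}(1+x)^{-2}H(x),\qquad x:=6y/t^2, \]
where $H=\sum H_nx^n$ is nonzero and holomorphic near $0$. With $\vartheta:=x\frac d{dx}$ the equation reads
\[ (\lambda-2+2\vartheta)(\lambda+5+2\vartheta)H-6(1+x)H'+x(\lambda-2+2\vartheta)(\lambda-3+2\vartheta)H=0. \]
Equivalently, with $H_{-1}:=0$,
\begin{equation}\label{Rec}
\begin{gathered}
6(n+1)H_{n+1}=A_nH_n+B_nH_{n-1},\\
A_n:=\lambda^2+(4n+3)\lambda+4n^2-10,\qquad B_n:=(\lambda+2n-4)(\lambda+2n-5).
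\end{gathered}
\end{equation}
Hence, the eigenspace is one-dimensional and we may take $H_0=1$. In Appendix \ref{AppRec} we show that $H_n=(\lambda-1)(\lambda-2)G_n(\lambda)$ for $n\ge2$, where the $G_n$ are polynomials such that $\sum G_n(\lambda)x^n$ has radius of convergence zero for $\Re\lambda\ge0$. This forces $\lambda\in\{1,2\}$.

A Jordan chain at one of these values would give a solution $e^{\lambda\tau}(\Phi_1+\tau\Phi_0)$, which is again bounded for $\tau\le0$. The convergent series associated with $\Phi_1$ would satisfy the $\lambda$-derivative of Eq.~\eqref{Rec}. Its coefficients would be $\partial_\lambda H_n+CH_n$, which equals $\pm G_n(\lambda)$ for $n\ge2$. This is impossible.
\end{proof}

\subsubsection{Time evolution for large $d$}

\begin{proposition}\label{Linear}
There is $\gamma\in(0,\frac12)$ such that for large $d$ there is a decomposition $1=P_0+P_1+P_2$ into uniformly bounded complementary projections on $X$ that commute with $S(\tau)$ and satisfy
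\[ \|S(\tau)P_0\|\lesssim e^{-\gamma\tau},\qquad S(\tau)P_1=e^\tau P_1,\qquad S(\tau)P_2=e^{\lambda_d\tau}P_2, \]
where $\lambda_d\to2$. Moreover, $P_i=\pi_i(\cdot)g_i$ for $i=1,2$, with uniformly bounded functionals $\pi_i$ and
\[ g_1:=\partial_ta_0(-1),\qquad g_2:=-P_2\,\partial_ca_c(-1)|_{c=0}. \]
\end{proposition}

\begin{proof}
By Lemma \ref{Compact} and Duhamel's formula, $S_\infty(1)-S_0(1)$ is compact, see \cite[Proposition IV.2.12]{EN}. Hence, the spectrum of $S_\infty(1)$ outside the closed disk of radius $e^{-1/2}$ consists of isolated eigenvalues of finite multiplicity. The spectral subspace for the eigenvalues of modulus at least $1$ is finite-dimensional and invariant under the semigroup. By Lemma \ref{Modes} it has dimension two. Thus, the spectrum consists of the simple eigenvalues $e$ and $e^2$ and a subset of an open disk of radius $e^{-\gamma}$, for some $\gamma\in(0,\frac12)$.

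By Lemma \ref{Compact}, $S_d(\tau)\to S_\infty(\tau)$ in norm, uniformly for $\tau\in[0,1]$. The resolvents of $S_d(1)$ therefore converge uniformly on the circle of radius $e^{-\gamma}$ and on small circles around $e$ and $e^2$. We take for $P_0,P_1,P_2$ the three Riesz projections. They are real, they converge in norm, and $P_1,P_2$ have rank one. Cauchy's formula for $S_d(1)^nP_0$ gives the decay estimate. On the ranges of $P_1$ and $P_2$ the semigroup acts by real exponentials with rates tending to $1$ and $2$. The first rate equals $1$, since time translation invariance gives $S_d(\tau)g_1=e^\tau g_1$. Finally, $g_1$ and $g_2$ converge to nonzero limits, which bounds the $\pi_i$.
\end{proof}

From now on $d$ is finite and so large that $\lambda_d\ge\frac{15}8$. Since $C_c^\infty(0,\infty)$ is dense in $X$, we can fix a radial Schwartz pair $h$ with
\begin{equation}\label{h}
\pi_2(h)=1,\qquad\|(1-P_2)h\|\le\tfrac12.
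\end{equation}

\subsection{Nonlinear perturbation theory}

\subsubsection{Solutions on the threshold}

Let $a$ be the solution with data \eqref{Data}, so that $a(0)=a_0(-1)+v+\alpha h$. For $T$ near $1$ we consider the rescaled solution
\begin{equation}\label{aT}
a^T(t):=D_Ta(T+Tt),\qquad t\ge-1.
\end{equation}
In similarity coordinates its initial value is
\[ \Phi_0(v,\alpha,T):=a_0(-1/T)-a_0(-1)+D_T(v+\alpha h)\in Z. \]

\begin{proposition}\label{Threshold}
If $\|v\|$ is small enough, depending on $d$, then there are $\alpha_*$ and $T_*$ with $|\alpha_*|+|T_*-1|\lesssim\|v\|$ such that the solution of Eq.~\eqref{Duh} with initial value $\Phi_0(v,\alpha_*,T_*)$ is global and satisfies
\begin{equation}\label{Decay}
\|\Phi(\tau)\|\lesssim e^{-\gamma\tau}\|\Phi(0)\|.
\end{equation}
\end{proposition}

\begin{proof}
Let $\Lambda_1:=1$ and $\Lambda_2:=\lambda_d$. For small $\Phi_0\in X$ consider the equation
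\begin{align*}
\Phi(\tau)={}&S(\tau)P_0\Phi_0+\int_0^\tau S(\tau-\tau')P_0Q(\Phi(\tau'))\,d\tau'\\
&-\sum_{i=1}^2\int_\tau^\infty e^{\Lambda_i(\tau-\tau')}P_iQ(\Phi(\tau'))\,d\tau'.
\end{align*}
By Proposition \ref{Linear} and Eq.~\eqref{Q}, the right hand side is a contraction on a small ball with respect to $\sup_\tau e^{\gamma\tau}\|\Phi(\tau)\|$. The fixed point has norm $O(\|\Phi_0\|)$, depends continuously on $\Phi_0$, and solves Eq.~\eqref{Duh}. It satisfies $\Phi(0)=\Phi_0$ if and only if
\[ C_i:=\pi_i(\Phi_0)+\int_0^\infty e^{-\Lambda_i\tau}\pi_i\big(Q(\Phi(\tau))\big)\,d\tau=0,\qquad i=1,2. \]
For $\Phi_0=\Phi_0(v,\alpha,T)$ these numbers are continuous in $(\alpha,T)$. As $D_Th\to h$ for $T\to1$,
\[ (C_1,C_2)=\big(T-1+\alpha\pi_1(h),\,\alpha\big)+O(\|v\|)+o(|\alpha|+|T-1|). \]
The linear part is invertible. Brouwer's fixed point theorem on a disk of radius $O(\|v\|)$ provides a zero.
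\end{proof}

\subsubsection{Solutions off the threshold}

We exploit the gap between the growth rates $1$ and $\lambda_d$.

\begin{lemma}\label{Gap}
Let $W(\tau)=S(\tau)W(0)+\int_0^\tau S(\tau-\tau')R(\tau')\,d\tau'$ on $[0,\tau_1]$, where
\[ \|R(\tau)\|\le\eta'\|W(\tau)\|+Ae^{-\frac32(\tau_1-\tau)}. \]
If $\eta'$ is below an absolute constant, then
\[ \|W(\tau)\|\lesssim\big(e^{\frac32\tau_1}\|W(0)\|+|\pi_2W(\tau_1)|+A\big)e^{-\frac32(\tau_1-\tau)}. \]
\end{lemma}

\begin{proof}
Let $m:=\sup e^{\frac32(\tau_1-\tau)}\|W(\tau)\|$. We estimate $(1-P_2)W$ from $0$ forward, using $\|S(\tau)(1-P_2)\|\lesssim e^\tau$, and $\pi_2W$ from $\tau_1$ backward. Since $1<\frac32<\frac{15}8\le\lambda_d$, we obtain
\[ m\lesssim e^{\frac32\tau_1}\|W(0)\|+|\pi_2W(\tau_1)|+A+\eta'm.\qedhere \]
\end{proof}

In the next statement $\varrho\in(0,1)$ is a fixed number. The implicit constants and the lower bound for $d$ may depend on it.

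\begin{proposition}\label{Shadow}
Let $\Phi$ be a global solution of Eq.~\eqref{Duh} that satisfies Eq.~\eqref{Decay}, and let
\begin{equation}\label{Cone}
w\in Z\setminus\{0\},\qquad\|(1-P_2)w\|\le|\pi_2w|.
\end{equation}
Assume that $\|\Phi(0)\|_Z+\|w\|_Z$ is small enough, depending on $d$. Let $\tilde a$ solve Eq.~\eqref{Evol} with $\tilde a(-1)=a_0(-1)+\Phi(0)+w$. Put
\[ (c,t_c):=\begin{cases}(-1,-1-\varrho)&\text{if }\pi_2w>0,\\(1,1)&\text{if }\pi_2w<0.\end{cases} \]
Then there is $\mu\simeq|\pi_2w|^{1/\lambda_d}$ such that $\tilde a$ exists on $[-1,\mu t_c]$ and
\[ \|D_\mu\tilde a(\mu t)-a_c(t)\|_Z\lesssim\frac1d\qquad\text{for }-\frac1\mu\le t\le t_c. \]
\end{proposition}

\begin{proof}
We write $\tilde a$ in similarity coordinates as $\Phi+\Psi$ and set $\beta:=\pi_2\Psi$. Let $\eta\in(0,\frac14)$ be a small absolute constant. We may assume $\|\Phi(0)\|_Z+\|w\|_Z\le1/d$.

\textit{Step 1. Growth of the unstable mode.} Choose $M_0\ge1$ with $\|S(\tau)(1-P_2)\|\le M_0e^\tau$. Suppose that $|\beta|\le2\eta$ and $\|(1-P_2)\Psi\|\le2M_0|\beta|$ on some interval $[0,\tau]$. By Eq.~\eqref{Q},
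\begin{equation}\label{beta}
|\beta'-\lambda_d\beta|\lesssim(\|\Phi\|+|\beta|)|\beta|,
\end{equation}
so $\beta'/\beta\ge\frac74$ there. It follows that
\[ \|(1-P_2)\Psi(\tau)\|\le M_0e^\tau|\beta(0)|+C\eta\int_0^\tau e^{\tau-\tau'}|\beta(\tau')|\,d\tau'\le\tfrac32M_0|\beta(\tau)|. \]
By continuity, these bounds persist until $|\beta|$ reaches $2\eta$. Since
\[ \pi_2\big(a_{c\eta}(-1)-a_0(-1)\big)=-c\eta+O(\eta^2) \]
has the sign of $\beta$, there is a first time $\tau_1$ with
\begin{equation}\label{Exit}
\beta(\tau_1)=\pi_2\big(a_{c\eta}(-1)-a_0(-1)\big),\qquad\|\Psi(\tau)\|\lesssim\eta e^{-\frac74(\tau_1-\tau)}\ \text{ on }[0,\tau_1].
\end{equation}
We define $\mu:=\sqrt\eta\,e^{-\tau_1}$. As $\|\Phi\|+|\beta|$ has bounded integral over $[0,\tau_1]$, Eq.~\eqref{beta} gives $|\beta(\tau_1)|\simeq e^{\lambda_d\tau_1}|\beta(0)|$. Hence, $\mu\simeq|\pi_2w|^{1/\lambda_d}$. In particular, $e^{-\tau_1/4}\le1/d$ if $w$ is small enough.

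\textit{Step 2. Comparison with the approximate solution.} In similarity coordinates $a_{c\mu^2}$ is represented by
\[ E(\tau):=a_{c\mu^2e^{2\tau}}(-1)-a_0(-1),\qquad\|E(\tau)\|_Z\lesssim\eta e^{-2(\tau_1-\tau)}. \]
By Eq.~\eqref{rc} it solves Eq.~\eqref{Duh} with an additional source of size $O(d^{-1}e^{-2(\tau_1-\tau)})$. By Eq.~\eqref{Q}, the difference $W:=\Psi-E$ satisfies
\[ \|Q(\Phi+\Psi)-Q(\Phi)-Q(E)\|\lesssim\eta\|W\|+\|\Phi\|\|E\|. \]
Furthermore, $\pi_2W(\tau_1)=0$ and $\|W(0)\|\lesssim e^{-\frac74\tau_1}$. Lemma \ref{Gap} yields $\|W(\tau)\|\lesssim d^{-1}e^{-\frac32(\tau_1-\tau)}$.

Let $z(t):=D_\mu\tilde a(\mu t)-a_c(t)$. For $\mu t=-e^{-\tau}$ with $\tau\in[0,\tau_1]$, that is, for $-1/\mu\le t\le-\eta^{-1/2}$, we conclude that
\[ |t|^{\frac12}\|z(t)\|=\|\Phi(\tau)+W(\tau)\|\lesssim\frac1d\Big(e^{-\gamma\tau}+e^{-\frac32(\tau_1-\tau)}\Big). \]
On the remaining fixed interval $[-\eta^{-1/2},t_c]$ we have $\|a_c\|\lesssim1$ and $\|r_c\|\lesssim1/d$. For large $d$, Eq.~\eqref{Tri} and Gronwall's inequality show that $z$ exists there and that $\|z\|\lesssim1/d$.

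\textit{Step 3. The other norms.} In the notation of Lemma \ref{Upgrade} we have shown that $\sup\varepsilon+\int\varepsilon/\ell\lesssim1/d$ on $[-1/\mu,t_c]$. The initial value $z(-1/\mu)=D_\mu(\Phi(0)+w-E(0))$ satisfies $\|z\|_Y\lesssim1/d$ and $\|\omega z\|_Y\lesssim\mu/d$. The lemma gives, in this order, $\|z\|_Y\lesssim1/d$, $|z|_0\lesssim1/(d\ell)$ and $\|\omega z\|_Y\lesssim1/d$ on the whole interval.
\end{proof}

\subsection{Blowup near $U_{-1}$}

We cannot quote \cite{DS,Ost} here, because we need a neighborhood of the ODE blowup whose size is independent of $d$. For pairs of real measures on $[0,\infty)$ we set
\[ \|(f,g)\|_{\mathcal M}:=\int d|f|+\int\frac{d|g|}{1+\omega}. \]
Let $[(u_0,u_1)]_R$ be the infimum of $\|(f,g)\|_{\mathcal M}$ over all pairs with $(u_0,u_1)=(\F f,\F g)$, as distributions, on $\{|x|<R\}$. Constants are represented by multiples of $\delta_0$. We note that
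\begin{equation}\label{Flat}
[(j(\omega\,\cdot)-1,0)]_3+[(0,j(\omega\,\cdot)-1)]_3\lesssim\omega^2.
\end{equation}
For $\omega\ge1$ this is trivial. For $\omega\le1$ let $\chi\in C_c^\infty(\R)$ be even and equal to $1$ on $[-3,3]$. The function $\chi(s)(\cos\omega s-1)$ has $H^1(\R)$ norm $O(\omega^2)$. It is thus the cosine transform of a function with $L^1$ norm $O(\omega^2)$. Setting $s=x\cdot\theta$ and averaging over $\theta$ proves Eq.~\eqref{Flat}.

\begin{lemma}\label{ODE}
There is $\eta_0>0$, independent of $d$, with the following property. If
\[ \big[u[-1]-(\sqrt2,\sqrt2)\big]_2<\eta_0, \]
then there is $T\in[-\frac12,\frac12]$ such that the solution exists for $-1\le t<T$, $|x|\le T-t$, and satisfies $|(T-t)u-\sqrt2|\lesssim(T-t)^{\frac12}$ there.
\end{lemma}

The proof is given in Appendix \ref{AppODE}.

\begin{proposition}\label{Blowup}
There is an absolute constant $\varrho\in(0,1)$ such that the following holds for every $C>0$ and all sufficiently large $d$. If $a$ solves Eq.~\eqref{Evol} and $\|(a-a_{-1})(-1-\varrho)\|_Z\le C/d$, then Lemma \ref{ODE} applies to $\varrho\,u(-1+\varrho t,\varrho x)$.
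\end{proposition}

\begin{proof}
At $t=-1-\varrho$ we have $\ell^2=\varrho(2+\varrho)$. After the indicated rescaling, the two components of $U_{-1}[t]$ are represented by measures with total masses
\[ \frac{\kappa(1+\varrho)}{2+\varrho}\qquad\text{and}\qquad\frac{2\kappa(1+\varrho)^2}{(2+\varrho)^2}-\frac{\kappa\varrho}{2+\varrho}. \]
Both equal $\sqrt2+O(\varrho+1/d)$. By Eq.~\eqref{km}, the absolute second moments of these measures are $O(\varrho^2/\ell^2)=O(\varrho)$. The rescaled contribution of $z=a-a_{-1}$ has $\mathcal M$ norm at most $2\varrho|z|_0$. By Eq.~\eqref{Flat}, the quantity in Lemma \ref{ODE} is $O(\varrho+(1+C)/d)$.
\end{proof}

\subsection{Global existence near $U_1$}

\begin{proposition}\label{Global}
Let $C>0$ and let $d$ be sufficiently large. If $a$ solves Eq.~\eqref{Evol} and $z:=a-a_1$ satisfies $\|z(1)\|_Z\le C/d$, then $a$ exists on $[1,\infty)$ and $\|z(t)\|_Z\lesssim(1+C)/d$ there. Moreover, $e^{it\omega}z(t)$ converges in $Z$ as $t\to\infty$.
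\end{proposition}

\begin{proof}
Let $I=[1,t_*]$ lie in the interval of existence. By Lemma \ref{Upgrade}, $z\in C(I,Z)$. We put
\[ n_\Omega:=\|z_\Omega(1)\|_H+\int_I\|(\partial_t+i\omega)z_\Omega\|_H\,dt,\qquad N_0:=\sum_\Omega n_\Omega,\qquad N_1:=\sum_\Omega\Omega n_\Omega. \]
Let $\varphi:=\Re z$. Duhamel's formula, Minkowski's inequality and Lemma \ref{Disp} give
\begin{equation}\label{Transfer}
\sup_I\|z_{\Omega'}\|_H\le n_{\Omega'},\qquad\big\|\langle\varphi_{\Omega'}(t)\rangle_\Omega\big\|_{L^2(I)}\lesssim d^{\frac14}\Omega^{\frac12}n_{\Omega'}.
\end{equation}
We write Eq.~\eqref{zEq} as
\[ (\partial_t+i\omega)z=i\omega^{-1}(V\star\varphi)+R,\qquad R:=i\omega^{-1}(3f\star\varphi\star\varphi+\varphi\star\varphi\star\varphi)-r_1, \]
where now $V:=3f\star f=3\kappa^2t^2k_2$. For $t\ge1$, Eq.~\eqref{km} gives
\[ |V|_0\lesssim t^{-2},\qquad|V|_{-2}\lesssim\|\omega^{-1}V\|_Y\lesssim1,\qquad|f|_0\lesssim t^{-1},\qquad\|f\|_Y\lesssim1. \]

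\textit{Step 1. The potential.} The potential is large and scale invariant. We control it by a bounded weight, in the spirit of Alinhac's ghost weight \cite{Ali}. For $\Lambda>0$ let
\[ m(t,\omega):=\exp\Big(-\frac{\Lambda t\omega}{1+t\omega}\Big). \]
The function $g:=\log(\omega^{-2}m)$ satisfies $\omega\partial_\omega g\le-2$, and $\omega\partial_\omega g$ and $(\omega\partial_\omega)^2g$ are bounded in terms of $\Lambda$. Therefore
\[ (\omega\partial_\omega)^2g+(\omega\partial_\omega g)^2+(d-2)\,\omega\partial_\omega g\le0 \]
if $d$ is large in terms of $\Lambda$. This says that $\omega^{-2}m$ is superharmonic. Lemma \ref{Newton} yields
\[ \int\omega^{-2}m\,|V\star\varphi|\le\int m\min\{|V|_{-2},\omega^{-2}|V|_0\}|z|\le C_1\int\frac{m|z|}{(1+t\omega)^2}, \]
where $C_1$ is independent of $\Lambda$. Since $\partial_tm=-\Lambda\omega(1+t\omega)^{-2}m$, we get
\[ \frac d{dt}\int\omega^{-1}m|z|\le(C_1-\Lambda)\int\frac{m|z|}{(1+t\omega)^2}+|R|_{-1}. \]
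We fix $\Lambda:=2C_1$. As $e^{-\Lambda}\le m\le1$, it follows that
\begin{equation}\label{Ghost}
\int_I\int_0^\infty\frac{|z|}{(1+t\omega)^2}\,d\omega\,dt\lesssim J:=\|z(1)\|_Y+\int_I\|R\|_Y\,dt.
\end{equation}
Next, Lemma \ref{ProdY} provides the two bounds
\[ \|\omega^{-1}(V\star\varphi_\Omega)\|_Y\lesssim\min\big\{|\varphi_\Omega|_0,\ \Omega^{-1}t^{-2}n_\Omega\big\}. \]
We use the first for $t\Omega\le A$ and the second for $t\Omega>A$, where $A\ge1$. By Eq.~\eqref{Ghost}, $N_0\lesssim A^2J+A^{-1}N_0$. For a large absolute constant $A$ the last term is absorbed. Since also $\|V\star\varphi\|_Y\lesssim t^{-2}N_0$, we obtain
\begin{equation}\label{LinEst}
N_0\lesssim J,\qquad N_1\lesssim\|\omega z(1)\|_Y+N_0+\int_I\|\omega R\|_Y\,dt.
\end{equation}

\textit{Step 2. The nonlinear terms.} Let $\Omega\ge\Omega',\Omega''$ and $\sigma\in\{-1,0\}$. By Eqs.~\eqref{Geo} and \eqref{Transfer},
\begin{align*}
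\int_I\|\omega^\sigma(\varphi_\Omega\star\varphi_{\Omega'}\star\varphi_{\Omega''})\|_Y\,dt&\lesssim\Omega^\sigma n_\Omega\int_I\langle\varphi_{\Omega'}\rangle_\Omega\langle\varphi_{\Omega''}\rangle_\Omega\,dt\\
&\lesssim d^{\frac12}\Omega^{\sigma+1}n_\Omega n_{\Omega'}n_{\Omega''}.
\end{align*}
In the same way, $F:=\varphi_\Omega\star\varphi_{\Omega'}$ satisfies $\|\omega^\sigma F\|_{L^2(I,Y)}\lesssim d^{\frac14}\Omega^{\sigma+\frac12}n_\Omega n_{\Omega'}$. By Lemma \ref{ProdY}, $\|\omega^\sigma(f\star F)\|_Y\lesssim t^{-1}\|\omega^\sigma F\|_Y$. Cauchy--Schwarz in $t$ now gives
\[ \int_I\|f\star F\|_Y\lesssim d^{\frac14}\Omega^{\frac12}n_\Omega n_{\Omega'},\qquad\int_{I\cap\{t\Omega\ge1\}}\|\omega^{-1}(f\star F)\|_Y\lesssim d^{\frac14}n_\Omega n_{\Omega'}. \]
For $t\Omega\le1$ we use instead that $\|\omega^{-1}(f\star F)\|_Y\lesssim\|f\|_Y|F|_{-1}\lesssim\Omega n_\Omega n_{\Omega'}$, whose integral is $O(n_\Omega n_{\Omega'})$.

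\textit{Step 3. Conclusion.} By Eq.~\eqref{rc}, $\int_1^\infty\|r_1\|_Z\,dt\lesssim1/d$. Summing the bounds of Step 2 and inserting them into Eq.~\eqref{LinEst}, we find
\begin{align*}
N_0&\lesssim(1+C)/d+d^{\frac14}N_0^2+d^{\frac12}N_0^3,\\
N_1&\lesssim(1+C)/d+N_0+d^{\frac14}N_0(N_0+N_1)+d^{\frac12}N_0^2N_1.
\end{align*}
The quantity $N_0$ depends continuously on $t_*$ and is at most $C/d$ for $t_*=1$. For large $d$ we obtain first $N_0\lesssim(1+C)/d$ and then $N_1\lesssim(1+C)/d$, uniformly in $t_*$. Hence, the solution is global and $\partial_t(e^{it\omega}z)\in L^1([1,\infty),Z)$.
\end{proof}

\subsection{Proof of Theorem \ref{Main}}

We fix $\varrho$ as in Proposition \ref{Blowup} and let $C$ be the constant in the last estimate of Proposition \ref{Shadow}. Then we choose $d_0$ so that all of the preceding results apply. Given $d\ge d_0$, we take $M$ large and $\delta$ small. For $\|v\|_{\mathcal H}\le\delta/M$, Proposition \ref{Threshold} provides $T_*$, $\alpha_*\in(-\delta,\delta)$ and $\Phi$, with $\alpha_*=0$ for $v=0$. The norm $\|\Phi(0)\|_Z$ tends to zero with $\delta$.

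Let $\alpha=\alpha_*$. Then $z:=a^{T_*}-a_0$ satisfies $|t|^{1/2}\|z(t)\|\lesssim|t|^\gamma$ on $[-1,0)$. Lemma \ref{Upgrade} with $c=0$ gives $|z(t)|_0\lesssim|t|^{\gamma-1}$, which is statement i).

Let $\alpha\ne\alpha_*$. By Eq.~\eqref{h}, $w:=(\alpha-\alpha_*)D_{T_*}h$ satisfies Eq.~\eqref{Cone} and $\pi_2w/(\alpha-\alpha_*)\in[\frac12,2]$. Thus, Proposition \ref{Shadow} applies to $\tilde a=a^{T_*}$. If $\alpha>\alpha_*$, then $c=-1$, and Proposition \ref{Blowup} gives statement ii) with $T=T_*+O(\mu)$ and a constant depending on $\alpha$. If $\alpha<\alpha_*$, then $c=1$, and Proposition \ref{Global} shows that $u$ is global. With $\mu':=T_*\mu$ we obtain
\begin{equation}\label{Close}
\big|\mu'u(T_*+\mu't,\mu'x)-U_1(t,x)\big|\lesssim\frac1d\qquad\text{for }t\ge-\frac1\mu,\ x\in\R^d.
\end{equation}
In particular, $u$ is bounded. Furthermore, $\|U_1(t,\cdot)\|_{L^\infty}\to0$ and $|z(t)-e^{-it\omega}z_+|_0\to0$ for some $z_+\in L^1$. The free wave $\F(e^{-it\omega}z_+)$ tends to zero uniformly. This follows from the dispersive estimate if $z_+\in C_c^\infty(0,\infty)$, and by density in general. Statement iii) is proved.

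The three alternatives exclude each other, by uniqueness in lightcones and because $\kappa\ne\sqrt2$. Finally, let $v,\tilde v$ have critical values $\alpha_*,\tilde\alpha_*$, and let $T_*=T_*(v)$. If $|\tilde\alpha_*-\alpha_*|$ exceeded a large multiple of $\|\tilde v-v\|$, then
\[ w:=D_{T_*}\big(\tilde v-v+(\tilde\alpha_*-\alpha_*)h\big) \]
would satisfy Eq.~\eqref{Cone}. By the preceding argument the solution for $(\tilde v,\tilde\alpha_*)$ would be of type ii) or iii), a contradiction. Hence, $\alpha_*$ is Lipschitz continuous. \qed

\section{Critical behavior -- Proof of Theorem \ref{Main2}}

The scale in the theorem is $\mu'\simeq(\alpha_*-\alpha)^{1/\lambda_d}$. Since $\sup|U_1|=\kappa/2$, the claim on the amplitude follows from Eq.~\eqref{Close}.

For universality, consider any sequence $(v_n,\alpha_n)$ with $\alpha_*(v_n)-\alpha_n\downarrow0$. Let $\Phi_n,\Psi_n$ be the corresponding functions in the proof of Proposition \ref{Shadow}, and let $\tau_n\to\infty$ be the times defined by Eq.~\eqref{Exit}. For fixed $L>0$ and large $n,n'$ we set
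\[ W(\tau):=(\Phi_n+\Psi_n)(\tau_n-L+\tau)-(\Phi_{n'}+\Psi_{n'})(\tau_{n'}-L+\tau),\qquad\tau\in[0,L]. \]
By Eqs.~\eqref{Decay} and \eqref{Exit}, $\|W(0)\|\lesssim e^{-\frac74L}+o(1)$ and $\pi_2W(L)=o(1)$ as $n,n'\to\infty$. Lemma \ref{Gap} with $A=0$ gives $\limsup\|W(L)\|\lesssim e^{-L/4}$. Since $L$ is arbitrary, $(\Phi_n+\Psi_n)(\tau_n)$ converges in $X$. Interlacing two sequences shows that the limit does not depend on the sequence.

In other words, the rescaled solutions $D_\mu\tilde a(\mu t)$ converge in $X$ at $t=-\eta^{-1/2}$. They stay within $O(1/d)$ of $a_1(t)$ in $Z$. By Eq.~\eqref{Tri} and Gronwall's inequality they converge in $X$ locally uniformly in $t\in\R$. The limit solves Eq.~\eqref{Evol} and defines a bounded solution $u_\sharp$ with $|u_\sharp-U_1|\lesssim1/d$. In physical space we obtain convergence in the sense of distributions. The bound in $Z$ controls the difference from $U_1$ in $L^\infty\cap\dot H^{d/2}$, uniformly in $t$. By Rellich's theorem and dominated convergence in $t$, the convergence holds in $L^2_{\mathrm{loc}}(\R^{1+d})$. \qed

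\appendix

\section{The recurrence relation}\label{AppRec}

We compare the ratios of consecutive coefficients with an explicit approximation, an idea used for mode stability by Costin, Donninger and Glogi\'c \cite{CDG}. For $H_0=1$, Eq.~\eqref{Rec} gives
\[ H_1=\tfrac16(\lambda-2)(\lambda+5),\qquad H_2=\tfrac1{72}(\lambda-1)(\lambda-2)(\lambda^2+13\lambda+48). \]
Since $B_2=\lambda(\lambda-1)$, all $H_n$ with $n\ge2$ have the form $(\lambda-1)(\lambda-2)G_n$ with polynomials $G_n$. Let $\Re\lambda\ge0$, so that $G_2\ne0$. We claim that
\begin{equation}\label{Ratio}
\rho_n:=\frac{6(n+1)G_{n+1}}{A_nG_n}\quad\text{satisfies}\quad|\rho_n|\ge\tfrac12\quad\text{for all }n\ge2.
\end{equation}
As $A_n/n\to\infty$, this implies that $\sum G_nx^n$ has radius of convergence zero.

First,
\[ \rho_2=1+12\,\frac\lambda{\lambda^2+11\lambda+6}\cdot\frac{\lambda+5}{\lambda^2+13\lambda+48}. \]
The reciprocals of the two fractions are $\lambda+11+\frac6\lambda$ and $\lambda+8+\frac8{\lambda+5}$, with real parts at least $11$ and $8$. Hence, $|\rho_2-1|\le\frac{12}{88}$. Next,
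\[ \rho_{n+1}=1+\frac{\epsilon_n}{\rho_n},\qquad\epsilon_n:=\frac{6(n+1)(\lambda+2n-2)(\lambda+2n-3)}{A_nA_{n+1}}. \]
For $n\ge2$ we have $A_n=(\lambda+p_n)(\lambda+q_n)$ with $0<p_n<q_n$, since the discriminant is $24n+49$ and the coefficients are positive. From $A_2(-1)<0$ and $A_n(4-2n)=18-6n$ we get $p_n\le2n-3$ and $p_{n+1}\le2n-2$. Now $|\lambda+s|/|\lambda+p|\le s/p$ for $0<p\le s$, and $|\lambda+q_n|\ge q_n$. Therefore $|\epsilon_n|$ is largest at $\lambda=0$, and
\[ |\epsilon_n|\le\frac{6(n+1)(2n-2)(2n-3)}{4(2n^2-5)(2n^2+4n-3)}\le\frac14. \]
The last inequality is equivalent to $4n^2(n-2)^2+4n^2+4n-21\ge0$, which holds for $n\ge2$. Eq.~\eqref{Ratio} follows by induction.

\section{Proof of Lemma \ref{ODE}}\label{AppODE}

Let $\nu\in(0,\frac12)$ be a small absolute constant. Suppose that $[u[-1]-(\sqrt2,\sqrt2)]_2<\eta\le\eta_0$. We extend the perturbation to $\R^d$ by a pair of measures with $\mathcal M$ norm less than $\eta$, and write the solution with the extended data as $\sqrt2/|t|+\F f(t)$. Then
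\[ \partial_t^2f+\omega^2f=6t^{-2}f+3\sqrt2\,|t|^{-1}f\star f+f\star f\star f. \]
The free propagator is bounded on $\mathcal M$ for bounded times, and the total variation is submultiplicative under $\star$. If $\eta_0$ is small in terms of $\nu$, the solution therefore exists on $[-1,-\nu]$, has size $O_\nu(\eta)$, and differs from the solution of the linearized equation by $O_\nu(\eta^2)$ in $\mathcal M$. It solves the original problem for $|x|<1-t$.

The linearized equation is diagonal in $\omega$. Let $m''+\omega^2m=6t^{-2}m$ and assume that $|m|+|m'|/(1+\omega)\le1$ at $t=-1$. By Gronwall's inequality this quantity remains $O(1)$ as long as $|t|\ge1/(1+\omega)$. For smaller $|t|$ we use the fundamental system $t^{-2}e_1(\omega t)$, $t^3e_2(\omega t)$, where $e_1,e_2$ are even entire functions equal to $1$ at the origin. Its Wronskian is $5$. If $(1+\omega)\nu<1$, we find at $t=-\nu$ that
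\[ |m|+\nu|m'|\lesssim\big((1+\omega)\nu\big)^{-2},\qquad|\nu m'-2m|\lesssim1. \]

We pass to $\tilde u(t,x):=\nu u(\nu t,\nu x)$. The frequency $\omega$ contributes $(\nu m,\nu^2m')j(\nu\omega x)$ to $\tilde u[-1]$. If $(1+\omega)\nu\ge1$, this has $\mathcal M$ norm $O(\nu)$. Otherwise, by Eq.~\eqref{Flat}, it equals the constant $\nu m\cdot(1,2)$ up to an error $O(\nu)$ in $[\cdot]_3$. Integrating over $\omega$, we obtain a real number $s=O_\nu(\eta)$ with
\[ \big[\tilde u[-1]-(\sqrt2,\sqrt2)+\sqrt2\,s\cdot(1,2)\big]_3\le C\nu\eta+C_\nu\eta^2. \]
The data of $\sqrt2/(s-t)$ at $t=-1$ are $(\sqrt2,\sqrt2)-\sqrt2\,s\cdot(1,2)+O(s^2)$. After translating time by $s$ and rescaling by $1+s$, we are back in the initial situation with $\eta$ replaced by $C'\nu\eta+C'_\nu\eta^2$. We fix first $\nu$ and then $\eta_0$ so that this is less than $\nu^{1/2}\eta$.

Iteration produces times $t_n$ and $T_n$, with $t_0=-1$, $T_0=0$, such that
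\[ T_n-t_{n+1}=\nu(T_n-t_n),\qquad|T_{n+1}-T_n|\lesssim\eta_0\nu^{n/2}(T_n-t_n). \]
For small $\eta_0$ we infer that $T_n-t_n\simeq\nu^n$ and that $T_n$ converges to some $T\in[-\frac12,\frac12]$ with $|T-T_n|\lesssim\eta_0\nu^{3n/2}$. For $t\in[t_n,t_{n+1}]$ the solution exists in the region $|x|<(T_n-t_n)+(T_n-t)$, which contains the ball $|x|\le T-t$. It satisfies $|(T_n-t)u-\sqrt2|\lesssim\nu^{n/2}$ there. Since $T-t\simeq\nu^n$ on this interval, the lemma follows. \qed

\begin{thebibliography}{99}

\bibitem{Ali} S.~Alinhac, The null condition for quasilinear wave equations in two space dimensions I, \emph{Invent. Math.} 145 (2001), 597--618.

\bibitem{BCT} P.~Bizo\'n, T.~Chmaj and Z.~Tabor, On blowup for semilinear wave equations with a focusing nonlinearity, \emph{Nonlinearity} 17 (2004), 2187--2201.

\bibitem{CDGMS} P.-N.~Chen, R.~Donninger, I.~Glogi\'c, M.~McNulty and B.~Sch\"orkhuber, Co-dimension one stable blowup for the quadratic wave equation beyond the light cone, \emph{Comm. Math. Phys.} 405 (2024).

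\bibitem{Cho} M.~W.~Choptuik, Universality and scaling in gravitational collapse of a massless scalar field, \emph{Phys. Rev. Lett.} 70 (1993), 9--12.

\bibitem{CM} P.~A.~Clarkson and E.~L.~Mansfield, Symmetry reductions and exact solutions of a class of nonlinear heat equations, \emph{Physica D} 70 (1994), 250--288.

\bibitem{Col} C.~Collot, Type II blow up manifolds for the energy supercritical semilinear wave equation, \emph{Mem. Amer. Math. Soc.} 252 (2018).

\bibitem{CDG} O.~Costin, R.~Donninger and I.~Glogi\'c, Mode stability of self-similar wave maps in higher dimensions, \emph{Comm. Math. Phys.} 351 (2017), 959--972.

\bibitem{CGS} E.~Csobo, I.~Glogi\'c and B.~Sch\"orkhuber, On blowup for the supercritical quadratic wave equation, \emph{Anal. PDE} 17 (2024), 617--680.

\bibitem{DD} W.~Dai and T.~Duyckaerts, Self-similar solutions of energy-supercritical focusing wave equations in all dimensions, arXiv:2004.08802.

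\bibitem{DS} R.~Donninger and B.~Sch\"orkhuber, Stable blowup for wave equations in odd space dimensions, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 34 (2017), 1181--1213.

\bibitem{DN} T.~Duyckaerts and G.~Negro, Global solutions with asymptotic self-similar behaviour for the cubic wave equation, arXiv:2304.09567.

\bibitem{EH} R.~Emparan and C.~P.~Herzog, Large $D$ limit of Einstein's equations, \emph{Rev. Mod. Phys.} 92 (2020), 045005.

\bibitem{EN} K.-J.~Engel and R.~Nagel, \emph{One-parameter semigroups for linear evolution equations}, Springer, New York, 2000.

\bibitem{GMS} I.~Glogi\'c, M.~Maliborski and B.~Sch\"orkhuber, Threshold for blowup for the supercritical cubic wave equation, \emph{Nonlinearity} 33 (2020), 2143--2158.

\bibitem{GS} I.~Glogi\'c and B.~Sch\"orkhuber, Co-dimension one stable blowup for the supercritical cubic wave equation, \emph{Adv. Math.} 390 (2021), 107930.

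\bibitem{KL} I.~K\'ad\'ar and W.~Li, Scattering and stability for ODE-type blow-up surfaces for focusing nonlinear wave equations, arXiv:2602.02715.

\bibitem{Kin} J.~F.~C.~Kingman, Random walks with spherical symmetry, \emph{Acta Math.} 109 (1963), 11--53.

\bibitem{KNS} J.~Krieger, K.~Nakanishi and W.~Schlag, Center-stable manifold of the ground state in the energy space for the critical wave equation, \emph{Math. Ann.} 361 (2015), 1--50.

\bibitem{Ost} M.~Ostermann, Stable blowup for focusing semilinear wave equations in all dimensions, \emph{Trans. Amer. Math. Soc.} 377 (2024), 4727--4778.

\bibitem{SSW} A.~Sanwal, B.~Sch\"orkhuber and D.~Wallauch, Stability of global self-similar solutions to the cubic wave equation and the wave maps equation, arXiv:2607.02493.

\end{thebibliography}
\end{document}
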